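\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.47cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\into}{\int^{\circ}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\curl}{curl}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ass}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Viscosity of a semi-dilute suspension of fibres]{On the effect of hydrodynamic screening on the viscosity of a semi-dilute suspension of rigid fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the effective viscosity of a random suspension of slender rigid fibres moving freely in a Stokes flow. In the semi-dilute regime the volume fraction $\phi$ is small, but each fibre has many others within one length. Batchelor predicted in 1971 that the stress per fibre is then inversely proportional to $\log(1/\phi)$. Shaqfeh and Fredrickson refined this denominator in 1990 to $\log(1/\phi)+\log\log(1/\phi)+c$. We prove this law for Poisson distributed cylinders with an arbitrary law of orientations, and we compute $c$. It follows from a formula which holds uniformly across the dilute and semi-dilute regimes, and which involves a Brinkman operator built from the resistance matrices of the fibres.
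\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the viscosity of a fluid loaded with rigid fibres of half-length $l$, radius $a\ll l$ and number density $n$. The suspension is called semi-dilute when $nl^3$ is large while contacts remain rare. The volume fraction $\phi$ is then tiny, and yet the fibres may carry most of the stress. By means of a cell model, {\sc G.K. Batchelor} \cite{B71} found that parallel fibres add a viscosity of order $nl^3/\log(1/\phi)$. Summing a multiple scattering series, Shaqfeh and Fredrickson \cite{SF} obtained the coefficient
\begin{equation}\label{SF}
\frac{8\pi n l^3}{3\,\big(\log(1/\phi)+\log\log(1/\phi)+c\big)},
\end{equation}
where $c$ depends on the shapes and orientations; see \cite{MS} for simulations. To the best of our knowledge this law has remained without proof, even at leading order. The rigorous expansions of the effective viscosity \cite{DG,GVH,HW} treat particles of given shapes at low concentration, which for fibres forces $nl^3\ll1$. The recent proof of Batchelor's sedimentation formula \cite{DG26} is also a dilute expansion. Slender-body theory is justified for one or finitely many fibres in \cite{MOS,HPS}, and the preprints \cite{HH1,HH2} homogenize the Stokes equations around slender bodies and thin trusses.

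We prove \eqref{SF} for Poisson distributed cylinders and identify $c$. Our starting point is the derivation of the Brinkman force by Hillairet, Moussa and Sueur \cite{HMS}. There, each particle responds to a local average of the flow through its resistance matrix, and the errors are controlled by the variational characterization of Stokes flows and by local divergence-free lifts. We apply this idea to force-free and torque-free fibres, for which the Brinkman medium is what each fibre sees of the others.

\subsection{Notations}
The viscosity of the fluid and the half-length $l$ are set to $1$. We write $D\psi$ for the symmetric gradient, $\hat f(k)=\int e^{-ik\cdot x}f$, and $\Pi(k)=\Id-k\otimes k/|k|^2$. The norm of $L^2(\R^3)$ is $\|\cdot\|_2$, and $\|\cdot\|$ is the norm of a matrix or an operator. In the space $\mathcal V=L^2((-1,1);\R^3)$ the scalar product is $F\cdot F'$ and the norm is $|F|$. Its elements are extended by zero to $\R$. We denote by $\gamma$ Euler's constant and by $J_0$ the usual Bessel function, and we set
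\[
j_0(\eta)=\frac{\sin\eta}{\eta},\qquad j_1=-j_0',\qquad \varpi=\frac3\pi\,j_1^2 .
\]
The function $\varpi$ is a probability density on $\R$. The symbols $\lesssim$, $\simeq$ and $O(\cdot)$ hide constants which depend only on the exponent $\delta$ of Assumption \ref{ass}, and $a$ is small in terms of $\delta$.

\subsection{The system}
A fibre is a pair $z=(x_z,p)\in\R^3\times\mathbb S^2$. For $r\geq a$ we set
\[
T_z(r)=\{x_z+sp+y:\ y\perp p,\ |y|\leq r,\ |s|\leq 1-a+r\},
\]
and the fibre occupies the cylinder $S_z=T_z(a)$. The fibres form a Poisson process $\cP$ with intensity $\lambda(\mathrm dz)=n\dd x\,\nu(\mathrm dp)$, where $\nu$ is a probability measure on $\mathbb S^2$. We put $\phi=2\pi na^2$.

Let $\mathcal A$ be the space of random divergence-free fields $\psi\in H^1_{\rm loc}(\R^3)$ whose gradient is stationary, square integrable and centred. Given a symmetric trace-free matrix $A$, we call $\psi\in\mathcal A$ \emph{admissible} if $A+D\psi=0$ on $S_z$ for all $z\in\cP$. The effective viscosity is the quadratic form given by the usual cell formula \cite{DG}:
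\begin{equation}\label{cell}
\inf_{\psi\text{ admissible}}2\,\E|A+D\psi|^2=2|A|^2+\mathcal E(A),\qquad \mathcal E(A):=\inf_{\psi\text{ admissible}}\E|\nabla\psi|^2 .
\end{equation}
Thus $\mathcal E(A)$ is the extra dissipation due to the fibres under the mean strain rate $A$. Their rigid velocities are free in the minimization. Fibres which overlap move as one body.

\subsection{Resistance matrix of a fibre}
We introduce
\[
\kappa^2=1+\frac{n}{\log(1/a)},\qquad L=2\log\frac1{a\kappa},\qquad \zeta=\frac{4\pi}{L},\qquad \kappa_0^2=2n\zeta,\qquad \M_p=2\Id-p\otimes p .
\]
It will turn out that $1/\kappa$ is the screening length and that $\zeta\M_p$ is the resistance matrix per unit length of a fibre. A free fibre resists only the non-rigid part of the flow. For a wave of frequency $\eta$ along its axis, this replaces $\M_p$ by
\[
\M_p(\eta)=(1-j_0^2)(\eta)\,p\otimes p+2\,(1-j_0^2-3j_1^2)(\eta)\,(\Id-p\otimes p).
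\]
Summing over the fibres gives a Brinkman symbol and its Green function:
\begin{equation}\label{Lambda}
\Lambda(k)=\kappa_0^2\int J_0(a|k\times q|)^2\,\M_q(k\cdot q)\,\nu(\mathrm dq),\qquad G(k)=\big(|k|^2+\Pi\Lambda\Pi\big)^{-1}\Pi .
\end{equation}
Finally we define
\begin{equation}\label{calL}
\mathcal L(p)=\frac1\pi\int_\R\varpi(\eta)\int_{p^\perp}J_0(a|k'|)^2\;p\cdot G(k'+\eta p)\,p\dd k'\dd\eta .
\end{equation}

\subsection{Assumptions}
Let $\varsigma=\sup\{|p\times q|:\ p,q\in\operatorname{supp}\nu\}$. The mean number of fibres which meet a given one is at most of order $na(a+\varsigma)$. Our only assumption is that this number is small.

\begin{ass}\label{ass}
For some $\delta\in(0,1]$, there holds $na(a+\varsigma)\leq a^\delta$.
\end{ass}

This allows $n\lesssim a^{-1+\delta}$ for any $\nu$, and $n\leq a^{-2+\delta}$ for parallel fibres. It implies
\begin{equation}\label{scales}
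a\kappa\leq a^{\delta/2},\qquad L\simeq\log(1/a),\qquad \kappa_0^2\simeq\kappa^2-1 .
\end{equation}

\subsection{Statement}

\begin{theorem}\label{thm1}
There are $a_0,C>0$, depending only on $\delta$, such that for $a\leq a_0$ and all $n,\nu$ satisfying Assumption \ref{ass} we have $\sup_p|\mathcal L(p)-L|\leq C$ and, for every $A$,
\[
\Big|\mathcal E(A)-\frac{8\pi n}{3}\int\frac{(p\cdot Ap)^2}{\mathcal L(p)}\,\nu(\mathrm dp)\Big|\leq\frac{Cn|A|^2}{L^3}.
\]
\end{theorem}

To describe the semi-dilute limit we set
\[
B(p,\eta)=\int_{q\neq\pm p}\M_q\,\nu(\mathrm dq)+\nu(\{p,-p\})\,\M_p(\eta).
\]
For a unit vector $\theta\perp p$, we let $B_\theta(p,\eta)$ be the restriction of $\Pi(\theta)B(p,\eta)\Pi(\theta)$ to the plane $\theta^\perp$. It is positive definite for $\eta\ne0$.

\begin{theorem}\label{thm2}
Fix $\delta$ and $\nu$. Let $a\to0$ under Assumption \ref{ass}, with $n/\log(1/a)\to\infty$. Then
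\[
\mathcal E(A)=\frac{8\pi n}{3}\int\frac{(p\cdot Ap)^2\,\nu(\mathrm dp)}{\log(1/\phi)+\log\log(1/\phi)+c_\nu(p)}+o\Big(\frac{n|A|^2}{\log^2(1/\phi)}\Big),
\]
where $c_\nu$ is the bounded function
\[
c_\nu(p)=-2\gamma-\frac1{2\pi}\int_\R\varpi(\eta)\int_{\mathbb S^2\cap p^\perp}p\cdot\big(\log B_\theta(p,\eta)\big)p\dd\theta\dd\eta .
\]
\end{theorem}

\begin{remark}
For the uniform law, $B=\frac53\Id$ and $\int(p\cdot Ap)^2\dd\nu=\frac2{15}|A|^2$. The effective viscosity is then the scalar
\[
1+\frac{8\pi n}{45\big(\log(1/\phi)+\log\log(1/\phi)-2\gamma-\log(5/3)+o(1)\big)} .
\]
For parallel fibres, $c_\nu=-2\gamma-\int\varpi\log(1-j_0^2)$. Numerically, these two constants are about $-1.665$ and $-0.84$. The values usually quoted from \cite{SF} for cylinders are $-0.66$ and $0.16$, that is, larger by about $1$. Theorem \ref{thm2} thus confirms the form of \eqref{SF} and the gap between the two constants, but not their quoted values. We have not traced the origin of this shift.
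\end{remark}

\begin{remark}\label{dilute}
If instead $n/\log(1/a)\to0$, then $\mathcal L(p)=2\log(4/a)-17/3+o(1)$, see Section \ref{sec4}. Theorem \ref{thm1} then gives back the two-term formula of \cite{B70} for isolated cylinders, with its classical constant.
\end{remark}

\subsection{Comments and organization of the paper}
Expanding around a Brinkman medium is the classical formal method of \cite{Ch,Ho,Hi,SF}. We do not sum the resulting series. Its first terms provide a trial velocity and a trial force, which bound $\mathcal E$ from both sides as in the hypercircle method \cite{PS}. Both are finite sums of multiple Poisson integrals, so their energies can be computed.

The results concern the instantaneous viscosity of the Poisson model, with given orientation statistics. We do not treat the evolution of these statistics, nor hard-core processes. The upper bound on $\mathcal E$ does pass to any stationary thinning of $\cP$, by monotonicity.

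Section \ref{sec2} contains the estimates for one and two fibres in the Brinkman medium. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec3} and \ref{sec4}. The divergence-free cut-offs and lifts are constructed in the appendix.

\section{The Stokes--Brinkman problem around fibres}\label{sec2}

\subsection{Standard statements}
Let $\mathcal H$ be the space of divergence-free fields in $L^6(\R^3)$ with gradient in $L^2(\R^3)$. For $|s|<1$, let $\langle\varphi\rangle_z(s)$ be the mean of $\varphi$ over the circle of radius $a$ centred at $x_z+sp$ and normal to $p$. Radial integration in the cross-sections and Sobolev's inequality give, for $a\leq r\leq1$,
\begin{equation}\label{trace}
|\langle\varphi\rangle_z|^2+r^{-2}\|\varphi\|^2_{L^2(T_z(r))}\lesssim L\,\|\nabla\varphi\|_2^2,\qquad\varphi\in\mathcal H .
\end{equation}
Let $\mathcal V_p\subset\mathcal V$ be the orthogonal complement of the functions $s\mapsto c+s\,\omega\times p$, with $c,\omega\in\R^3$. The orthogonal projection $Q_p$ onto $\mathcal V_p$ commutes with $\M_p$. We define
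\[
\tau_z\varphi=(\zeta\M_p)^{1/2}Q_p\langle\varphi\rangle_z\in\mathcal V_p .
\]
Then $\tau_z\varphi=0$ if $\varphi$ is rigid on $S_z$, and $|\tau_z\varphi|\lesssim\|\nabla\varphi\|_2$ on $\mathcal H$. For a plane wave one finds
\[
|\tau_z(e^{ik\cdot x}v)|^2=2\zeta\,J_0(a|k\times p|)^2\;\bar v\cdot\M_p(k\cdot p)\,v .
\]
By Plancherel's formula, $\Lambda$ is therefore the symbol of the quadratic form $\int|\tau_z\varphi|^2\lambda(\mathrm dz)$. We record that
\begin{equation}\label{jj}
1-j_0^2\simeq\min(1,\eta^2),\qquad 1-j_0^2-3j_1^2\simeq\min(1,\eta^4).
\end{equation}
In particular $\|\Lambda(k)\|\lesssim\kappa_0^2\min(1,|k|^2)$, and
\[
(\varphi,\varphi')_\Lambda=\int\nabla\varphi:\nabla\varphi'+\int\tau_z\varphi\cdot\tau_z\varphi'\,\lambda(\mathrm dz)
\]
is an equivalent scalar product on $\mathcal H$. For $F\in\mathcal V_p$ we define $W_zF$ and $W_z^0F$ in $\mathcal H$ by
\[
(W_zF,\varphi)_\Lambda=\int\nabla W^0_zF:\nabla\varphi=F\cdot\tau_z\varphi\qquad\text{for all }\varphi\in\mathcal H,
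\]
and we put $g(z,z')=\tau_zW_{z'}$. Then
\begin{equation}\label{basic}
\|\nabla W_zF\|_2+\|\nabla W^0_zF\|_2\lesssim|F|,\qquad\|g(z,z')\|\lesssim1 .
\end{equation}
In Fourier variables, with $\sigma_{z,F}(k)=e^{-ik\cdot x_z}J_0(a|k\times p|)\,(\zeta\M_p)^{1/2}\hat F(k\cdot p)$, we have
\begin{equation}\label{fourier}
\widehat{W_zF}=G\sigma_{z,F},\qquad F\cdot g(z,z')F'=(W_zF,W_{z'}F')_\Lambda=\int\bar\sigma_{z,F}\cdot G\,\sigma_{z',F'}\frac{\mathrm dk}{(2\pi)^3}.
\end{equation}

We also need some Poisson calculus, for which we refer to \cite[Chapters 4, 12 and 18]{LP}. Mecke's formula reads
\[
\E\sum_{z_1,\dots,z_j\in\cP\text{ distinct}}f(z_1,\dots,z_j,\cP)=\int\E f\Big(z_1,\dots,z_j,\cP+\sum_i\delta_{z_i}\Big)\dd\lambda^j .
\]
Let $I_j(h)$ be the multiple integral of a square integrable kernel $h$, not necessarily symmetric, with respect to $\cP-\lambda$. For $j\geq1$ these integrals are centred, and those of different orders are orthogonal. Moreover $\E|I_j(h)|^2=\sum_\pi\int h\cdot(h\circ\pi)\dd\lambda^j$, where $\pi$ runs over the permutations of the variables. We have
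\begin{gather}
I_1(h)(\cP+\delta_z)=I_1(h)+h(z),\qquad I_2(h)(\cP+\delta_z)=I_2(h)+I_1\big(h(z,\cdot)+h(\cdot,z)\big),\label{add}\\
\sum_{z\in\cP}I_j(h(z,\cdot))(\cP-\delta_z)=I_{j+1}(h)+I_j\Big(\int h(z,\cdot)\,\lambda(\mathrm dz)\Big),\label{sum}
\end{gather}
where in \eqref{sum} the kernel vanishes for $z$ outside a set of finite measure.

For a translation invariant function of $j$ fibres, $\into$ denotes its integral against $\lambda^j$ with the centre of one fibre restricted to the unit cube. It does not matter which fibre is chosen. A kernel $h$ with values in $L^2(\R^3)$ is called \emph{covariant} if it commutes with translations. If moreover $\into\|h\|_2^2<\infty$, then $I_j(h)$ is a stationary field and
\begin{equation}\label{iso}
\E|I_j(h)|^2=\sum_\pi\into(h,h\circ\pi)_{L^2(\R^3)}\leq j!\into\|h\|_2^2 .
\end{equation}

\subsection{Remarks on the Brinkman symbol}
We compare $G$ with $G_\kappa=\Pi/(|k|^2+\kappa^2)$. We have $\|G\|\leq|k|^{-2}$, $G\Lambda G\leq G$ and $G-G_\kappa=G(\kappa^2-\Lambda)G_\kappa$. Hence
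\begin{equation}\label{m}
\|G-G_\kappa\|+\|G\Lambda G\|\lesssim m(k):=\frac{\kappa^2\|G(k)\|}{|k|^2+\kappa^2}\leq\min\Big(\frac1{|k|^2},\frac{\kappa^2}{|k|^4}\Big).
\end{equation}
The symbol $\Lambda$ may degenerate, for instance at frequencies orthogonal to a family of parallel fibres. The next lemma shows that such frequencies are few, whatever the law $\nu$.

\begin{lemma}\label{shell}
For $p\in\mathbb S^2$, $F\in\mathcal V$ and $R>0$,
\[
\int_{R/2\leq|k|\leq R}m(k)\,|\hat F(k\cdot p)|^2\dd k\lesssim\min\big((R/\kappa)^{1/4},(\kappa/R)^2\big)\,|F|^2 .
\]
\end{lemma}

\begin{proof}
We have $\int_{|k|\leq R}|\hat F(k\cdot p)|^2\dd k\lesssim R^2|F|^2$ and $\sup|\hat F|\lesssim|F|$. With \eqref{m}, the first bound settles the case $R\geq\kappa$ and the second one the case $R\leq\kappa\leq2$.

Now let $\kappa\geq2$ and $|k|\leq\kappa$. By \eqref{scales} and \eqref{jj},
\begin{equation}\label{vartheta}
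\Lambda(k)\gtrsim\kappa^2\vartheta(k)\,\Id,\qquad\text{where}\quad\vartheta(k)=\int\min(1,|k\cdot q|)^4\,\nu(\mathrm dq).
\end{equation}
Hence $m\lesssim|k|^{-7/4}\kappa^{-1/4}\vartheta^{-1/8}$. Jensen's inequality gives
\[
\vartheta(k)^{-1/8}\leq1+\int|k\cdot q|^{-1/2}\,\mathbf 1_{|k\cdot q|\leq1}\,\nu(\mathrm dq).
\]
The last term has integral $O(R^2)$ over the ball $\{|k|\leq R\}$. The two bounds on $\hat F$ then yield $\int_{|k|\leq R}\vartheta^{-1/8}|\hat F(k\cdot p)|^2\dd k\lesssim R^2|F|^2$, which concludes the proof.
\end{proof}

Summing over dyadic shells, we get
\begin{equation}\label{msum}
\int(1+|k|/\kappa)^{1/2}\,m(k)\,|\hat F(k\cdot p)|^2\dd k\lesssim|F|^2 .
\end{equation}
Let $g_\kappa(z,z')$ be defined by \eqref{fourier} with $G_\kappa$ in place of $G$. The Cauchy--Schwarz inequality and \eqref{msum} give
\begin{equation}\label{gk}
\|g(z,z')-g_\kappa(z,z')\|\lesssim L^{-1}.
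\end{equation}

\begin{lemma}\label{L2}
Let $F_p\in\mathcal V_p$ be random, with $\E|F_p|^2\leq1$ for all $p$. Then
\[
n\int\E\|W_{(0,p)}F_p\|_2^2\,\nu(\mathrm dp)\lesssim L .
\]
\end{lemma}

\begin{proof}
Write $\sigma_p=\sigma_{(0,p),F_p}$. Since $|\bar v\cdot\sigma_p(k)|\leq|F_p|\,|\tau_{(0,p)}(e^{ik\cdot x}v)|$ for every $v\in\mathbb C^3$, we have $n\int\E[\sigma_p\otimes\bar\sigma_p]\dd\nu\leq\Lambda$. Therefore $n\int\E|G\sigma_p|^2\dd\nu\leq\operatorname{tr}(G\Lambda G)\lesssim|k|^{-2}$.

We use this bound on the set $\mathcal B=\{|k|\leq2\}\cup\{|k|\leq\kappa,\ \vartheta(k)\leq1/2\}$. If $\vartheta(k)\leq1/2$, then $\nu\{q:|k\cdot q|<1\}\geq1/2$. By Fubini's theorem, such $k$ with $|k|\leq R$ fill a set of measure $O(R^2)$. So $\int_{\mathcal B}|k|^{-2}\dd k\lesssim1+\log\kappa\lesssim L$.

Outside $\mathcal B$ we have $\|G\|\lesssim(|k|^2+\kappa^2)^{-1}$ by \eqref{vartheta}, and the contribution is $O(n\zeta\kappa^{-2})=O(1)$.
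\end{proof}

\subsection{One fibre}
We set $\Delta_z=g(z,z)-1$ on $\mathcal V_p$, and
\[
|F|_*^2=\int_\R(1+|\eta|/\kappa)^{1/2}\,|\hat F(\eta)|^2\dd\eta .
\]
The following lemma says that $\zeta\M_p$ is indeed the resistance matrix, and that $W_zF$ is almost constant on each cross-section of the fibre.

\begin{lemma}\label{one}
For $F\in\mathcal V_p$ there holds
\[
|\Delta_zF|\lesssim L^{-1}|F|_*,\qquad\|\nabla W_zF\|^2_{L^2(S_z)}\lesssim(a\kappa)^{1/4}|F|_*^2 .
\]
\end{lemma}

\begin{proof}
We take $x_z=0$ and write $k=k'+\eta p$ with $k'\perp p$.

\emph{First estimate.} By \eqref{gk} we may replace $g$ with $g_\kappa$. The operator $g_\kappa(z,z)$ is the compression to $\mathcal V_p$ of the Fourier multiplier $\zeta\M_p^{1/2}H(\eta)\M_p^{1/2}$, where
\[
H(\eta)=\frac1{4\pi^2}\int_{p^\perp}J_0(a|k'|)^2\,G_\kappa(k'+\eta p)\dd k' .
\]
Let $\beta^2=\kappa^2+\eta^2$, and assume first that $a\beta\leq1$. Since $J_0(t)^2\lesssim\min(1,1/t)$, the regions $|k'|\leq\beta$ and $|k'|\geq1/a$ contribute $O(1)$. In between, $G_\kappa=\Pi(k')|k'|^{-2}+O(\beta|k'|^{-3})$ and $J_0^2=1+O(a^2|k'|^2)$. The angular mean of $\Pi(k')$ is $\M_p^{-1}$. Hence
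\[
H(\eta)=\frac1{2\pi}\log\frac1{a\beta}\;\M_p^{-1}+O(1)=(\zeta\M_p)^{-1}+O\big(1+\log(\beta/\kappa)\big).
\]
The last expression remains valid if $a\beta>1$, because then $H=O(1)$ and $L\leq2\log(\beta/\kappa)$. The first estimate follows.

\emph{Second estimate.} We split $W_zF$ according to whether $|\eta|>K$ or $|\eta|\leq K$, where $K=(\kappa/a)^{1/2}$. As $\zeta\int J_0(a|k'|)^2(|k'|^2+\kappa^2)^{-1}\dd k'\lesssim1$, the Dirichlet energy of the first part over $\R^3$ is at most of order
\[
\int_{|\eta|>K}|\hat F|^2\dd\eta\leq(a\kappa)^{1/4}|F|_*^2 .
\]
For $|\eta|\leq K$ we have
\[
\Big|k\otimes G(k)-k'\otimes\frac{\Pi(k')}{|k'|^2}\Big|\lesssim\min\Big(\frac1{|k'|},\frac K{|k'|^2}\Big).
\]
Up to a factor $i$, the symbol $J_0(a|k'|)\,k'\otimes\Pi(k')|k'|^{-2}$ is the two-dimensional Fourier transform of the gradient of the planar Stokes flow created by a uniform force on the circle of radius $a$. This flow is constant inside the circle. Indeed, its entries are linear combinations of second derivatives of the circular mean of the biharmonic fundamental solution. Inside the circle this mean is smooth, radial and biharmonic, hence a quadratic polynomial.

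So only the difference of the two symbols contributes in $S_z$. On each line parallel to $p$ which meets the interior of $S_z$, the gradient of the second part has therefore an $L^2$ norm at most of order
\[
|F|\int_{p^\perp}|J_0(a|k'|)|\min\Big(\frac1{|k'|},\frac K{|k'|^2}\Big)\dd k'\lesssim K\log\frac2{aK}\;|F| .
\]
Its Dirichlet energy in $S_z$ is thus $O(aK|F|^2)$, and $aK=(a\kappa)^{1/2}$.
\end{proof}

\subsection{Two fibres}
Given $z=(x_z,p)$ and $z'=(x_{z'},q)$, we choose measurably a unit vector $e=e(p,q)=e(q,p)$ orthogonal to $p$ and $q$. We set
\[
t=e\cdot(x_{z'}-x_z),\qquad\Theta(z,z')=1+(\kappa|t|)^{-1/2}.
\]

\begin{lemma}\label{two}
For $F\in\mathcal V_p$ and $F'\in\mathcal V_q$,
\begin{gather}
\int\Big(|g(z',z)F|_*^2+\Theta(z,z')\,|g(z',z)F|^2\Big)\lambda(\mathrm dz')\lesssim L^{-1}|F|^2,\label{two1}\\
\|g(z,z')\|^2\lesssim L^{-2}\,\Theta(z,z'),\qquad\|\nabla W_{z'}F'\|^2_{L^2(S_z)}\lesssim(a\kappa)^{1/2}\,\Theta(z,z')\,|F'|^2 .\label{two2}
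\end{gather}
\end{lemma}

\begin{proof}
\emph{Proof of \eqref{two1}.} Let $\varphi=W_zF$. For fixed $q$, the $\mathcal V$-valued function $x'\mapsto\tau_{(x',q)}\varphi$ has Fourier transform $\Phi_q(k)=\tau_{(0,q)}(e^{ik\cdot x}\hat\varphi(k))$. By \eqref{fourier} and \eqref{m},
\[
n\int|\Phi_q(k)|^2\,\nu(\mathrm dq)=\bar{\hat\varphi}\cdot\Lambda\hat\varphi\lesssim\zeta\,m(k)\,|\hat F(k\cdot p)|^2 .
\]
The function $\Phi=\Phi_q(k)$ is of the form $Q_q(e^{is\,k\cdot q}v)$, and so $\|\Phi\|_{H^1(-1,1)}\lesssim(1+|k|)|\Phi|$. For $|k\cdot q|\leq1$ this follows from \eqref{jj} and a Taylor expansion of the exponential, the axial and transverse parts of $v$ being treated separately. Extension by zero is bounded on $H^{1/4}$. By interpolation we get $|\Phi|_*^2\lesssim(1+|k|/\kappa)^{1/2}|\Phi|^2$. Plancherel's formula and \eqref{msum} now bound the first term in \eqref{two1}. The second one is bounded in the same way, after applying in the direction $e$ the Hardy inequality
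\[
\int_\R|t|^{-1/2}|f(t)|^2\dd t\lesssim\int_\R|\omega|^{1/2}|\hat f(\omega)|^2\dd\omega .
\]

\emph{Proof of \eqref{two2}.} If $|t|\leq4a$, both bounds follow from \eqref{basic}, since $L\lesssim(a\kappa)^{-1/4}$. Let $|t|>4a$. A line parallel to $p$ which meets $S_z$ and a line parallel to $q$ which meets $S_{z'}$ are then at distance at least $|t|/2$.

The kernel of $G_\kappa$ is $Y_\kappa\Id+\kappa^{-2}\nabla^2(Y_0-Y_\kappa)$, where $Y_\kappa=e^{-\kappa|x|}/(4\pi|x|)$. It is $O(|x|^{-1}(1+\kappa|x|)^{-2})$ and its gradient is $O(|x|^{-2})$. Schur's test between two such lines gives $\|g_\kappa(z,z')\|\lesssim\zeta\log(2+1/(\kappa|t|))$. With \eqref{gk}, this proves the first bound.

The same test shows that the field with Fourier transform $G_\kappa\sigma_{z',F'}$ has Dirichlet energy $O(a^2t^{-2}|F'|^2)$ in $S_z$, and $a^2t^{-2}\leq(a\kappa)^{1/2}\Theta$. The remaining field $\varphi$, with $\hat\varphi=(G-G_\kappa)\sigma_{z',F'}$, satisfies $\|\nabla\varphi\|_2\lesssim|F'|$ and $\|\nabla^2\varphi\|_2\lesssim\kappa|F'|$ by \eqref{m} and \eqref{msum}. The inequalities of H\"older and Ladyzhenskaya in the planes normal to $p$ give
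\[
\|\nabla\varphi\|^2_{L^2(S_z)}\lesssim a\,\|\nabla\varphi\|_2\|\nabla^2\varphi\|_2\lesssim a\kappa\,|F'|^2 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

We normalize $|A|=1$. An admissible field $\psi$ satisfies $\tau_z\psi=b_z$ for all $z\in\cP$, where
\[
b_z(s)=-\tau_z(Ax)(s)=-\zeta^{1/2}(p\cdot Ap)\,s\,p,\qquad|b_z|^2=\tfrac23\zeta\,(p\cdot Ap)^2,\qquad|b_z|_*^2\lesssim L^{-1}.
\]

\subsection{Uniform bounds for the trial field}
We define covariant kernels with values in $\mathcal H$ by
\[
h_1(z)=W_zb_z,\qquad h_2(z,z')=-W_z\,g(z,z')b_{z'},\qquad h_3(z,z',z'')=W^0_z\,g(z,z')g(z',z'')b_{z''},
\]
and we set
\[
u_1=I_1(h_1),\qquad u_2=I_2(h_2),\qquad\tilde u=u_1+u_2,\qquad U_3=I_3(\nabla h_3).
\]
We also write $\xi_z=\tau_zu_1=I_1(g(z,\cdot)b_\cdot)$ and $y_z=I_1(h_2(\cdot,z))$. The first is the flow seen by a test fibre $z$. The second is the random echo of the flow which this fibre creates.

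We apply Lemma \ref{two}, restricting to the unit cube the fibre which carries $b$. This gives
\begin{align}
\into\E|\xi_z|_*^2&=\into|g(z,z')b_{z'}|_*^2\lesssim nL^{-2},\label{b1}\\
\into\E|\tau_zu_2|^2&\leq2\into|g(z,z')g(z',z'')b_{z''}|^2\lesssim nL^{-3},\label{b2}\\
\into\E|\tau_zy_z|^2&=\into|g(z,z')g(z',z)b_z|^2\lesssim nL^{-4}.\label{b3}
\end{align}
For \eqref{b2} we used \eqref{two1} twice. For \eqref{b3} we used \eqref{two2} and then \eqref{two1}.

\begin{lemma}\label{unif}
The field $\tilde u$ is stationary and belongs to $\mathcal A$. Moreover
\[
\E|\tilde u|^2\lesssim1,\qquad\E|\nabla\tilde u|^2\lesssim nL^{-1},\qquad\E|U_3|^2\lesssim nL^{-3},\qquad\sup_z\E\big[|\xi_z|^2+\|\nabla y_z\|_2^2\big]\lesssim L^{-1}.
\]
\end{lemma}

\begin{proof}
The bounds on $\nabla\tilde u$, $U_3$ and $\nabla y_z$ follow from \eqref{basic}, \eqref{iso}, \eqref{two1}, \eqref{b1} and \eqref{b2}. Lemma \ref{L2} with $|b_z|^2\lesssim L^{-1}$ gives $\E|u_1|^2\lesssim1$. By stationarity, $\E|\xi_z|^2\lesssim\zeta\,\E|u_1|^2\lesssim L^{-1}$ for every $z$. Lemma \ref{L2} applies again and gives $\E|u_2|^2\leq2\into\E\|W_z\xi_z\|_2^2\lesssim1$.
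\end{proof}

\subsection{Road map of the rest of the proof of Theorem \ref{thm1}}
We shall prove three facts. First, the field $U=\nabla\tilde u+U_3$ is created by forces carried by the fibres, with zero resultant and zero torque on each of them. This will give
\begin{equation}\label{dual}
\E[U:\nabla\psi]=\into|b_z|^2\qquad\text{for every admissible }\psi .
\end{equation}
Second, the number $\mathcal J=2\into|b_z|^2-\E|U|^2$ satisfies
\begin{equation}\label{lead}
\mathcal J=\frac{8\pi n}{3}\int\frac{(p\cdot Ap)^2}{\mathcal L(p)}\,\nu(\mathrm dp)+O(nL^{-3}).
\end{equation}
Third, $\tilde u$ is almost admissible: there is $w\in\mathcal A$ such that
\begin{equation}\label{primal}
\tilde u-w\text{ is admissible},\qquad\E|\nabla w|^2\lesssim nL^{-3}.
\end{equation}
These facts imply the theorem. Indeed, \eqref{dual} shows that $\E|\nabla\psi|^2=\mathcal J+\E|\nabla\psi-U|^2$ for every admissible $\psi$. By \eqref{primal} and Lemma \ref{unif},
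\[
\mathcal J\leq\mathcal E(A)\leq\mathcal J+\E|\nabla w+U_3|^2\leq\mathcal J+O(nL^{-3}).
\]
The bound on $\mathcal L(p)-L$ is obtained along with \eqref{lead}.

\subsection{The forces on the fibres}
We prove \eqref{dual}. The map $\tau_z$ is bounded on $H^1(S_z)$ and vanishes on constants. By Riesz' theorem there is a bounded linear map $\Sigma_z$ from $\mathcal V_p$ to the $L^2$ matrix fields supported in $S_z$, covariant in $z$, such that
\[
\int\Sigma_zF:\nabla\varphi=F\cdot\tau_z\varphi\qquad\text{for all }\varphi\in H^1_{\rm loc}.
\]
Its norm depends on $a$, which does not matter here. The map $\Sigma^\Lambda\varphi=\int\Sigma_z\tau_z\varphi\,\lambda(\mathrm dz)$ is bounded from $\mathcal H$ to $L^2(\R^3)$. We define
\[
F_z=b_z-\tau_z\tilde u(\cP-\delta_z),\qquad\Sigma=\sum_{z\in\cP}\Sigma_zF_z .
\]
Let $\psi$ be admissible. By stationarity, Mecke's formula and $\E\tilde u=0$,
\begin{equation}\label{work}
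\E[\Sigma:\nabla\psi]=\E\sum_{z\in\cP,\ x_z\in[0,1)^3}F_z\cdot\tau_z\psi=\E\sum_{z\in\cP,\ x_z\in[0,1)^3}F_z\cdot b_z=\into|b_z|^2 .
\end{equation}
On the other hand, \eqref{sum} gives $\Sigma=\E\Sigma+I_1(s_1)+I_2(s_2)+I_3(s_3)$, with
\begin{gather*}
s_1(z)=\Sigma_zb_z-\Sigma^\Lambda h_1(z),\qquad s_2(z,z')=-\Sigma_z\,g(z,z')b_{z'}-\Sigma^\Lambda h_2(z,z'),\\
s_3(z,z',z'')=\Sigma_z\,g(z,z')g(z',z'')b_{z''}.
\end{gather*}
By the definitions of $W_z$ and $W^0_z$, each $s_j-\nabla h_j$ is orthogonal in $L^2(\R^3)$ to $\nabla\mathcal H$. It can thus be written as $\pi_j\Id+\Xi_j$, where $\pi_j$ and $\Xi_j$ are covariant, are bounded in $L^2(\R^3)$ by $C\|s_j-\nabla h_j\|_2$, and $\operatorname{div}\Xi_j=0$.

The field $I_j(\pi_j)\Id$ is orthogonal to $\nabla\psi$ because $\operatorname{div}\psi=0$. The constant $\E\Sigma$ and the fields $I_j(\Xi_j)$ are stationary and divergence-free, hence orthogonal to every centred stationary gradient \cite[Chapter 7]{JKO}. Therefore $\E[\Sigma:\nabla\psi]=\E[U:\nabla\psi]$, and \eqref{work} is \eqref{dual}.

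\subsection{The leading term}
By orthogonality, $\E|U|^2=\E|\nabla u_1|^2+\E|\nabla u_2|^2+\E|U_3|^2$, and the last term is $O(nL^{-3})$. We write the Dirichlet energy of $h_1$ as $(h_1,h_1)_\Lambda-\int|\tau_{z'}h_1|^2\lambda(\mathrm dz')$. This gives
\begin{equation}\label{e1}
\E|\nabla u_1|^2=\into b_z\cdot g(z,z)b_z-\into\E|\xi_z|^2 .
\end{equation}
In the formula \eqref{iso} for $\E|\nabla u_2|^2$, we may replace the Dirichlet product by $(\cdot,\cdot)_\Lambda$ at a cost $O(nL^{-3})$, thanks to \eqref{b2}. Hence
\[
\E|\nabla u_2|^2=\into\E\big[\xi_z\cdot g(z,z)\xi_z\big]+\into\big(g(z,z')b_{z'}\big)\cdot\big(g(z,z')g(z',z)b_z\big)+O(nL^{-3}).
\]
The second term is $O(nL^{-3})$ by \eqref{b1}, \eqref{b3} and the Cauchy--Schwarz inequality. The first one equals $\into\E|\xi_z|^2+O(nL^{-3})$ by Lemma \ref{one} and \eqref{b1}. It cancels the last term of \eqref{e1}, and we are left with
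\[
\mathcal J=\into\big(2|b_z|^2-b_z\cdot g(z,z)b_z\big)+O(nL^{-3}).
\]

The Fourier transform of $s\mathbf 1_{|s|<1}$ is $-2ij_1$. So for $F(s)=sp$, formulas \eqref{fourier} and \eqref{calL} give
\[
F\cdot g(z,z)F=\frac{\mathcal L(p)}{L}\,|F|^2 .
\]
Lemma \ref{one} then shows that $\mathcal L(p)=L+O(1)$. Consequently $2-\mathcal L(p)/L=L/\mathcal L(p)+O(L^{-2})$. Since $|b_z|^2=\frac{8\pi}{3L}(p\cdot Ap)^2$, we obtain \eqref{lead}.

\subsection{The first remainder: isolated fibres}
It remains to prove \eqref{primal}. We fix $d=a^{1-\delta/100}$ and say that $z$ and $z'$ are \emph{linked} if $T_z(2d)$ meets $T_{z'}(2d)$. The centres of the fibres of direction $q$ linked to $z$ lie within a distance $O(d)$ of a parallelogram of area $4|p\times q|$. So for $p\in\operatorname{supp}\nu$, the $\lambda$-measure of the fibres linked to $z$ is at most a number $\varepsilon$ such that
\begin{equation}\label{eps}
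\varepsilon\lesssim nd(d+\varsigma)\leq a^{49\delta/50}.
\end{equation}
By Cayley's formula for the number of trees,
\begin{equation}\label{cayley}
\frac1{(k-1)!}\into\mathbf 1_{\{z_1,\dots,z_k\}\text{ is connected}}\leq\frac{k^{k-2}}{(k-1)!}\,n\,\varepsilon^{k-1}\leq n\,e^k\varepsilon^{k-1}.
\end{equation}
In particular the connected components of $\cP$, which we call clusters, are almost surely finite.

We number the fibres $z_1,\dots,z_k$ of a cluster $\mathfrak c$ in the lexicographic order of their centres, and we set $v=A(x-x_{z_1})+\tilde u$. We shall construct, in a way that commutes with translations, a divergence-free field $w_{\mathfrak c}\in H^1(\R^3)$ such that
\[
\operatorname{supp}w_{\mathfrak c}\subset\bigcup_jT_{z_j}(2d),\qquad D(v-w_{\mathfrak c})=0\quad\text{on }\bigcup_jS_{z_j}.
\]
These supports are disjoint. The field $w=\sum_{\mathfrak c}w_{\mathfrak c}$ is stationary, and $\E|\nabla w|^2$ is the mean of the sum of $\|\nabla w_{\mathfrak c}\|_2^2$ over the clusters with $x_{z_1}\in[0,1)^3$. Once this is finite, $\E\nabla w=0$ because $\int\nabla w_{\mathfrak c}=0$, and $\tilde u-w$ is admissible.

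If $\mathfrak c=\{z\}$, we take for $w_{\mathfrak c}$ the lift of Lemma \ref{lift}. By Mecke's formula and \eqref{add}, the isolated fibres contribute to $\E|\nabla w|^2$ at most a constant times
\begin{equation}\label{isol}
\into\E\Big[|\tau_zv_z|^2+(d/a)^2\,\|\nabla v_z\|^2_{L^2(S_z)}\Big],\qquad v_z=A(x-x_z)+\tilde u+W_z(b_z-\xi_z)+y_z .
\end{equation}
The main terms cancel in $\tau_zv_z$:
\[
\tau_zv_z=-b_z+\xi_z+\tau_zu_2+g(z,z)(b_z-\xi_z)+\tau_zy_z=\Delta_z(b_z-\xi_z)+\tau_zu_2+\tau_zy_z .
\]
Lemma \ref{one} and \eqref{b1}--\eqref{b3} then give $\into\E|\tau_zv_z|^2\lesssim nL^{-3}$.

We turn to the gradient of $v_z$ in $S_z$. By stationarity and Lemma \ref{unif}, the first two terms of $v_z$ have a mean energy $O(a^2+a^2n)$ there. The third term is estimated by Lemma \ref{one} and \eqref{b1}. For the last one, Lemma \ref{two} gives
\[
\E\|\nabla y_z\|^2_{L^2(S_z)}\lesssim(a\kappa)^{1/2}\int\Theta(z,z')\,|g(z',z)b_z|^2\,\lambda(\mathrm dz')\lesssim(a\kappa)^{1/2}.
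\]
Altogether $\into\E\|\nabla v_z\|^2_{L^2(S_z)}\lesssim na^{\delta/8}$. As $(d/a)^2=a^{-\delta/50}$, the quantity \eqref{isol} is $O(nL^{-3})$.

\subsection{The second remainder: clusters}
For $k\geq2$ we arrange that $w_{\mathfrak c}=v$ on all the fibres of $\mathfrak c$. Let $k_0=\lceil14/\delta\rceil$.

If $k\leq k_0$, we compose the cut-offs of Lemma \ref{cut} at decreasing radii, in the manner of \cite{FRZ}. We set
\[
r_j=10^{k-j}a,\qquad v_0=v,\qquad v_j=v_{j-1}-\mathcal C_{z_j,r_j}v_{j-1},\qquad w_{\mathfrak c}=v-v_k .
\]
The field $v_i$ vanishes on $T_{z_i}(r_i)$. By the locality of the cut-offs, a later step $j$ reduces the radius of the cylinder on which the field vanishes by at most $3r_j$. Since $3\sum_{j>i}r_j\leq r_i-a$, the field $v_k$ vanishes on $S_{z_i}$. For small $a$ the support of $w_{\mathfrak c}$ is as required, and
\begin{equation}\label{small}
\|\nabla w_{\mathfrak c}\|_2^2\lesssim\int_{O}\big(a^{-2}|v|^2+|\nabla v|^2\big),\qquad O=\bigcup_jT_{z_j}(10^{k_0}a).
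\end{equation}

If $k>k_0$, a crude construction suffices. Let $O'$ be a cylinder centred at $x_{z_1}$, of radius and half-length $10k$. Formula \eqref{pot} provides $\Phi$ with $\curl\Phi=v$ in $O'$ and $\|\Phi\|_{H^1(O')}\lesssim k\|v\|_{H^1(O')}$. Let $\chi$ be equal to $1$ on the fibres of $\mathfrak c$ and supported in their $a$-neighbourhood, with $|\nabla\chi|\lesssim a^{-1}$ and $|\nabla^2\chi|\lesssim a^{-2}$. Then $w_{\mathfrak c}=\chi v+\nabla\chi\times\Phi$ is divergence-free and
\begin{equation}\label{large}
\|\nabla w_{\mathfrak c}\|_2^2\lesssim a^{-4}k^2\,\|v\|^2_{H^1(O')}.
\end{equation}

We now apply Mecke's formula with $k$ points. By \eqref{add}, inserting $z_1,\dots,z_k$ in $\cP$ turns $\tilde u$ into $\tilde u+\varphi$, where
\[
\varphi=\sum_j\big(W_{z_j}(b_{z_j}-\xi_{z_j})+y_{z_j}\big)+\sum_{i\neq j}h_2(z_i,z_j)\in\mathcal H .
\]
By \eqref{basic} and Lemma \ref{unif}, $\E\|\nabla\varphi\|_2^2\lesssim k^4$. We estimate $\tilde u$ by Lemma \ref{unif}, and $\varphi$ by \eqref{trace} or Sobolev's inequality. As $na^2\leq1$, the right-hand side of \eqref{small} has mean $O(L)$, and that of \eqref{large} has mean $O(a^{-6}k^{8})$. By \eqref{eps} and \eqref{cayley}, the clusters with $k\geq2$ contribute to $\E|\nabla w|^2$ at most a constant times
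\[
n\,\varepsilon L+n\,a^{-6}\sum_{k>k_0}k^{8}e^k\varepsilon^{k-1}\lesssim n\,a^{\delta/2}\lesssim nL^{-3}.
\]
This proves \eqref{primal} and completes the proof of Theorem \ref{thm1}.

\section{Proof of Theorem \ref{thm2}}\label{sec4}

Here $\kappa_0\simeq\kappa\to\infty$ and $a\kappa_0\to0$. We have $L=\log(1/\phi)+\log\log(1/\phi)+O(1)$, so that $\mathcal L(p)-\log(1/\phi)-\log\log(1/\phi)$ is uniformly bounded. By Theorem \ref{thm1} and dominated convergence, it suffices to prove that this quantity tends to $c_\nu(p)$ for each $p$. We write $G=G_{\kappa_0}+(G-G_{\kappa_0})$ in \eqref{calL}.

\subsection{The isotropic part}
For $k=k'+\eta p$ we have
\[
p\cdot G_{\kappa_0}(k)\,p=\frac1{|k|^2+\kappa_0^2}-\frac{\eta^2}{|k|^2(|k|^2+\kappa_0^2)} .
\]
The integral in $k'$ of the last term is at most $\pi$ and tends to zero for each $\eta$. For the first term we use the classical identity, with modified Bessel functions,
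\begin{equation}\label{IK}
\frac1\pi\int_{\R^2}\frac{J_0(a|k'|)^2}{|k'|^2+\beta^2}\dd k'=2\,\mathrm I_0(a\beta)\,\mathrm K_0(a\beta)=2\log\frac2{a\beta}-2\gamma+o(1)\qquad\text{as }a\beta\to0 .
\end{equation}
With $\beta^2=\kappa_0^2+\eta^2$, the left-hand side differs from $2\log(1/(a\kappa_0))$ by $O(\log(2+|\eta|))$ uniformly, which is integrable against $\varpi$. Since $(a\kappa_0)^2=4\phi/L$, the contribution of $G_{\kappa_0}$ to $\mathcal L(p)$ is
\[
\log\frac L\phi-2\gamma+o(1)=\log(1/\phi)+\log\log(1/\phi)-2\gamma+o(1).
\]

\subsection{The effect of the orientations}
We have $\|G-G_{\kappa_0}\|\lesssim m$, as in \eqref{m}. By Lemma \ref{shell}, the frequencies outside $\{\epsilon\kappa_0\leq|k|\leq\kappa_0/\epsilon\}$ contribute $O(\epsilon^{1/4})$. Inside this region $\kappa_0^2\|G-G_{\kappa_0}\|\leq2\epsilon^{-2}$, and we substitute $k'=\kappa_0\rho\theta$ with $\rho>0$ and $\theta\in\mathbb S^2\cap p^\perp$.

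The sets $\{q\neq\pm p:\ q\cdot\theta=0\}$ are disjoint for distinct lines $\R\theta$. So they are $\nu$-negligible for all but countably many $\theta$. For the other $\theta$ and fixed $\rho,\eta$, we have $|k\cdot q|\to\infty$ for $\nu$-almost every $q\neq\pm p$, while $k\cdot p=\eta$. Hence $\Lambda(k)/\kappa_0^2\to B(p,\eta)$, and also $\Pi(k)\to\Pi(\theta)$.

We pass to the limit by dominated convergence and then let $\epsilon\to0$. The limiting integrand is integrable by Fatou's lemma and \eqref{msum}. The contribution of $G-G_{\kappa_0}$ thus tends to
\[
\frac1\pi\int_\R\varpi(\eta)\int_{\mathbb S^2\cap p^\perp}\int_0^\infty p\cdot\Big[(\rho^2+B_\theta)^{-1}-(\rho^2+1)^{-1}\Big]p\;\rho\dd\rho\dd\theta\dd\eta .
\]
The integral in $\rho$ equals $-\frac12\,p\cdot(\log B_\theta)p$. This proves Theorem \ref{thm2}.

\subsection{The dilute limit}
In the situation of Remark \ref{dilute} we have $\kappa_0\to0$. As $\|G-\Pi/|k|^2\|\lesssim\min(|k|^{-2},\kappa_0^2|k|^{-4})$, we may replace $G$ by $\Pi/|k|^2$ in \eqref{calL}, up to $o(1)$. Using \eqref{IK} with $\beta=|\eta|$, together with $\int\eta^2|k|^{-4}\dd k'=\pi$, we get
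\[
\mathcal L(p)=2\log(2/a)-2\gamma-1-2\int_\R\varpi(\eta)\log|\eta|\dd\eta+o(1).
\]
Differentiating the Weber--Schafheitlin formula for $\int_0^\infty J_{3/2}(t)^2\,t^{-\mu}\dd t$ at $\mu=1$ shows that the last integral is $7/3-\gamma-\log2$. This gives the value announced in Remark \ref{dilute}.

\section{Appendix}

We construct here the two local operators used in Section \ref{sec3}. We take $z=(0,e_3)$ and write $x=(x',x_3)$ and $T(r)=T_z(r)$. The first operator relies on an averaged Poincar\'e homotopy in the spirit of \cite{IL}, applied in each cross-section.

\begin{lemma}\label{cut}
Let $a\leq r\leq1$. There is a linear map $\mathcal C_{z,r}$, acting on divergence-free fields $v\in H^1(T(5r/4))$, with the following properties. The field $\mathcal C_{z,r}v\in H^1_0(T(5r/4))$ is divergence-free and equals $v$ on $T(r)$. Its value at $x$ depends only on $v$ in $B(x,3r)$. With norms taken in $L^2(T(5r/4))$,
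\[
\|\mathcal C_{z,r}v\|_{L^2}\lesssim\|v\|_{L^2},\qquad\|\nabla\mathcal C_{z,r}v\|_{L^2}\lesssim r^{-1}\|v\|_{L^2}+\|\nabla v\|_{L^2}.
\]
\end{lemma}

\begin{proof}
We define
\begin{equation}\label{pot}
\Phi(x)=\frac1{\pi r^2}\int_{|y'|<r}\int_0^1(v_1,v_2,tv_3)\big(y'+t(x'-y'),x_3\big)\times(x'-y',0)\dd t\dd y' .
\end{equation}
We identify $v$ with a closed $2$-form. The inner integral is then the homotopy operator for the retraction of the cylinder onto the line $\{x'=y'\}$. A $2$-form vanishes on a line, so $\curl\Phi=v$. We change variables in $x'$ when $t\geq1/2$ and in $y'$ when $t\leq1/2$. This gives
\[
\|\Phi\|_{L^2}\lesssim r\|v\|_{L^2},\qquad\|\nabla\Phi\|_{L^2}\lesssim\|v\|_{L^2}+r\|\nabla v\|_{L^2}.
\]
The same holds on a circular cylinder of any radius and length. It remains to set $\mathcal C_{z,r}v=\curl(\chi\Phi)=\chi v+\nabla\chi\times\Phi$, where $\chi=1$ on $T(r)$, $\chi$ is supported in the interior of $T(5r/4)$, and $|\nabla^j\chi|\lesssim r^{-j}$ for $j\leq2$.
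\end{proof}

\begin{lemma}\label{lift}
Let $d=a^{1-\delta/100}$. To each divergence-free $v\in H^1(S_z)$ one can associate linearly a divergence-free $w\in H^1_0(T(2d))$ such that $D(v-w)=0$ on $S_z$ and
\[
\|\nabla w\|_2^2\lesssim|\tau_zv|^2+(d/a)^2\,\|\nabla v\|^2_{L^2(S_z)} .
\]
\end{lemma}

\begin{proof}
Let $\mathsf e=\|\nabla v\|_{L^2(S_z)}$, and let $h(s)$ be the mean of $v$ over the cross-section $\{x_3=s\}$. Then $|h'|\lesssim\mathsf e/a$, and the two-dimensional Poincar\'e and trace inequalities give
\[
a^{-1}\|v-h\|_{L^2(S_z)}+|h-\langle v\rangle_z|\lesssim\mathsf e .
\]
We have $h-Q_{e_3}h=c+s\,\omega\times e_3$ with $\omega\perp e_3$ and $|\omega|\lesssim\mathsf e/a$. Subtracting $c+\omega\times x$ from $v$ leaves $Dv$ and $\tau_zv$ unchanged, and multiplies $\mathsf e$ by at most a constant. We may therefore assume that $h=Q_{e_3}h$, so that
\begin{equation}\label{hbound}
|h|\lesssim L^{1/2}|\tau_zv|+\mathsf e .
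\end{equation}

\emph{The slowly varying part.} We extend $h$ by even reflection at $\pm1$ and mollify it at scale $d$. This gives a function $\tilde h$ which satisfies, in $L^2(-2,2)$, the bounds $\|\tilde h\|\lesssim|h|$, $\|\tilde h'\|+d\|\tilde h''\|\lesssim\mathsf e/a$ and $\|\tilde h-h\|\lesssim\mathsf e\,d/a$. The field
\[
v^\sharp(x)=\tilde h(x_3)-\tfrac12\tilde h_3'(x_3)\,(x',0)
\]
is divergence-free. For $a\leq r\leq2d$ it satisfies
\[
r^{-1}\|v^\sharp\|_{L^2(T(r))}\lesssim|h|+\mathsf e\,d/a,\qquad\|\nabla v^\sharp\|_{L^2(T(r))}\lesssim\mathsf e\,d/a .
\]
Let $N=\lfloor\log_2(d/a)\rfloor\simeq L$ and $w^\sharp=N^{-1}\sum_{j=1}^N\mathcal C_{z,2^ja}v^\sharp$. Then $w^\sharp=v^\sharp$ on $S_z$. The gradient of the $j$-th term is $\mathbf 1_{T(2^ja)}\nabla v^\sharp$ plus a field supported in the shell $T(\frac54 2^ja)\setminus T(2^ja)$. These shells are disjoint, so that
\[
\|\nabla w^\sharp\|_2^2\lesssim N^{-1}|h|^2+(d/a)^2\mathsf e^2 .
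\]

\emph{The rest.} On $S_z$, the field $v^\flat=v-v^\sharp$ satisfies
\[
a^{-1}\|v^\flat\|_{L^2(S_z)}+\|\nabla v^\flat\|_{L^2(S_z)}\lesssim\mathsf e\,d/a .
\]
We extend it to $T(5a/4)$ by a higher order reflection, as in \cite{KMPT}. We view $v^\flat$ as a closed $2$-form and take $3\rho_1^*v^\flat-2\rho_2^*v^\flat$, where $\rho_j$ changes the radial coordinate $r$ into $a-j(r-a)$. On the lateral boundary, the components without $\mathrm dr$ are multiplied by $3-2=1$ and the others by $-3+4=1$. So the extension is in $H^1$ and divergence-free. We do the same in the variable $x_3$ at both ends. By scaling, the extended field obeys the same bound on $T(5a/4)$.

The field $w=w^\sharp+\mathcal C_{z,a}v^\flat$ equals $v$ on $S_z$. Lemma \ref{cut} and \eqref{hbound} give the estimate.
\end{proof}

\end{document}
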